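\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thm*}{Theorem}

\def\Z{\mathbb Z}
\def\kk{\Bbbk}
\def\OO{\mathbb O}
\def\bH{\mathbf H}
\def\T{\mathsf T}
\def\D{\mathcal D}
\def\U{\mathcal U}
\def\dU{\dot{\mathcal U}}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\one{\mathbf 1}
\def\bi{\mathbf i}
\def\bj{\mathbf j}
\def\bm{\mathbf m}
\def\se{\mathsf e}
\def\sm{\mathrm{sm}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\END}{END}
\DeclareMathOperator{\EXT}{EXT}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pol}{Pol}

\begin{document}

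\title{Decategorification of categorified quantum groups\\ at roots of unity of prime power order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mathfrak g$ be of type A, D or E and let $\ell$ be a power of a prime $p$. We prove that the Khovanov--Lauda--Rouquier 2-category of $\mathfrak g$ in characteristic $p$, equipped with the divided powers of its $p$-differential, decategorifies to Lusztig's quantum group with $q^2$ of order $\ell$. The strands of thickness less than $\ell$ give the small quantum group.
\end{abstract}

\section{Introduction}

The categorified quantum group $\U$ of \cite{KL3,Rou} can be decategorified in several ways. Its split Grothendieck ring is Lusztig's integral form. \v Zivkovi\'c \cite{Z} showed for $\mathfrak{sl}_3$ that the trace gives the same ring, using a strongly upper-triangular basis of the positive part. Traces in type ADE were then computed in \cite{BHLW,SVV}. The program of Crane and Frenkel \cite{CF}, from which the subject grew, needs a decategorification in which $q$ is a root of unity. That is the case studied here.

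Khovanov \cite{Kh} proposed to reach roots of unity through derivations with $\partial^p=0$ in characteristic $p$. Khovanov and Qi \cite{KQ} found such a derivation on the positive part of $\U$. They conjectured that it yields the positive part of the small quantum group, and proved this for $\mathfrak{sl}_2$. Stephens \cite{Ste} treated the positive part for $\mathfrak{sl}_3$. Elias and Qi \cite{EQ1,EQ2} treated the whole of quantum $\mathfrak{sl}_2$, in both the small and the divided power form. These results have two limitations. Like \cite{Z}, they rest on an explicit list of indecomposable 1-morphisms, which exists only in very small rank. Also, the order of the root of unity has to be prime. We treat the whole quantum group in every type ADE, and every prime power order.

Let $\kk$ be a field of characteristic $p$, let $\ell=p^r$ with $r\geq1$, and put
\begin{equation*}
\OO=\Z[q,q^{-1}]/(\Phi_\ell(q^2)),
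\end{equation*}
where $\Phi_\ell$ is the cyclotomic polynomial. The divided powers $\partial^{(m)}$ with $m<\ell$ span a Hopf algebra $H$ which acts on the 2-morphisms of $\U$. In Section \ref{sec:tools} we form a derived category of $H$-equivariant modules. A module which is bounded below becomes zero in it if $\partial^{(\ell/p)}$ acts freely. We write $K_0$ for the Grothendieck group of all compact objects of this category. For $\ell=p$ this is the usual $p$-DG Grothendieck group.

Let $\dU$ be the 2-category generated by all divided powers $\E_i^{(a)}$, $\F_i^{(a)}$, and let $\dU_\sm$ be its full sub-2-category generated by those with $a<\ell$. Our main result is Theorem \ref{Final}.

\begin{thm*}
In every type ADE and for every prime power $\ell$ there are isomorphisms
\begin{equation*}
K_0(\dU)\cong\dot{\mathbf U}_\OO,\qquad K_0(\dU_\sm)\cong\dot{\mathbf u}_\OO
\end{equation*}
of $\OO$-algebras.
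\end{thm*}

Here $\dot{\mathbf U}_\OO$ is Lusztig's idempotented divided power form and $\dot{\mathbf u}_\OO$ is the small quantum group. We make three comments.
\begin{itemize}
\item The vanishing relations of the small quantum group hold before decategorification. For example $\E_i^\ell$ is a zero object. We know of no earlier categorification of a small quantum group with $r\geq2$, even for $\mathfrak{sl}_2$.
\item The same isomorphisms hold for the positive parts (Theorem \ref{poz}). For $\ell=p$ the small one is the statement of \cite[Conjecture 4.18]{KQ} for graphs of type ADE. We prove nothing outside these types.
\item Prime powers are the only orders accessible to cocommutative Hopf algebras. A finite-dimensional module in a proper thick tensor ideal has dimension $0$ in $\kk$. So if the quotient by the ideal has Grothendieck ring $\Z[q,q^{-1}]/(\Phi_\ell(q^2))$, with $q$ the grading shift, then $\Phi_\ell(1)=0$ in $\kk$. For $\ell>1$ this forces $\ell$ to be a power of the characteristic.
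\end{itemize}

In place of an upper-triangular basis we use a chain of idempotent ideals, coming from the PBW basis and its categorification \cite{BKM}. An ideal which is stratifying in the ordinary sense need not be so in the equivariant derived category, and a stratum can have too large a Grothendieck group. The key to both problems is Proposition \ref{root}: the root modules carry an action of \emph{all} divided powers of $\partial$, and this action can be chosen to be free. It follows that every stratum is, equivariantly, a matrix algebra tensored with symmetric polynomials (Proposition \ref{cusp}). The Grothendieck group of such an algebra is controlled by a t-structure built from simple $SL_2$-modules (Proposition \ref{KD}). As in \cite{Z}, we pass to the whole 2-category by separating upward from downward strands.

Several ingredients are borrowed. The derivation and its extension to an action of $\mathfrak{sl}_2$ are from \cite{KQ,EQ1,EQ3,GL}; a related action of the Steenrod algebra appears in \cite{BC}. Verdier quotients of stable categories were used to categorify cyclotomic rings in \cite{LQ}. Testing freeness on the top divided power comes from the theory of support varieties \cite{SFB}. Our choice of $SL_2$-modules was suggested by the simple objects of the higher Verlinde categories \cite{BEO}.

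\section{Grothendieck groups at a root of unity}\label{sec:tools}

All algebras and modules are $\Z$-graded, and $q$ is the upward shift. The symbols $\Hom$ and $\Ext$ refer to degree $0$, while $\HOM$, $\END$ and $\EXT$ are sums over all degrees. We put $n=\ell/p$. Then $\Phi_\ell(q^2)=1+q^{2n}+\dots+q^{2(\ell-n)}$, so $\OO$ is a free abelian group of rank $2(\ell-n)$.

\subsection{The base category}

Let $\bH$ be the divided power Hopf algebra over $\kk$, with basis $\partial^{(m)}$ of degree $2m$ for $m\geq0$. We describe its actions by the series $g_t=\sum_mt^m\partial^{(m)}$, which is group-like and satisfies $g_sg_t=g_{s+t}$. Let $H_j$ be the Hopf subalgebra spanned by the $\partial^{(m)}$ with $m<p^j$, and put
\begin{equation*}
H=H_r,\qquad H'=H_{r-1},\qquad d=\partial^{(n)},\qquad W=H/H'_+H=\kk[d]/(d^p).
\end{equation*}
As an algebra, $H=H'\otimes\kk[d]/(d^p)$. The exact sequence
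\begin{equation}\label{y}
0\to q^{2\ell}\kk\to q^{2n}W\xrightarrow{\,d\,}W\to\kk\to0
\end{equation}
defines a class $y\in\Ext^2_H(\kk,q^{2\ell}\kk)$.

\begin{defn}
For an $H$-module $M$ and $j\in\Z$ let
\begin{equation*}
\T^j(M)=\varinjlim_s\Ext_H^{j+2s}(\kk,q^{2s\ell}M),
\end{equation*}
where the maps are multiplication by $y$. We call $M$ \emph{acyclic} if $\T^j(q^wM)=0$ for all $j$ and $w$.
\end{defn}

Note that $\T^j(M)=\T^{j-2}(q^{-2\ell}M)$.

\begin{lem}\label{bounds}
\begin{enumerate}
\item If $M$ is bounded below and free over $\kk[d]/(d^p)$, then $M$ is acyclic.
\item If $M$ lives in positive degrees, then $\T^j(M)=0$ for $j\leq0$.
\item If $M$ lives in degrees greater than $-2(\ell-n)$, then $\T^j(M)=0$ for $j<0$.
\end{enumerate}
\end{lem}
\begin{proof}
The algebras $H$ and $H'$ are tensor products of algebras $\kk[u]/(u^p)$ with $u=\partial^{(p^i)}$. Resolve $\kk$ by the tensor product of the periodic resolutions. Over $H'$ the $j$-th term is generated in degrees at most $jn$. Over $H$ it is generated in degrees at most $j\ell$ for even $j$, and at most $(j-1)\ell+2n$ for odd $j$. This gives (2) and (3). In (1) we have
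\begin{equation*}
\Ext_H^{j+2s}(\kk,q^{2s\ell+w}M)=\Ext_{H'}^{j+2s}(\kk,q^{2s\ell+w}\ker d),
\end{equation*}
which vanishes for large $s$ because $\ell>n$.
\end{proof}

We regard $\bH$ as the algebra of distributions on the upper unipotent subgroup of $G=SL_2$. A $G$-module is then an $\bH$-module graded by weights. Let $L(a)$ be the simple module of highest weight $a$. It is self-dual. For $a<n$ it is generated over $H'$ by its lowest weight vector, and its $H'$-socle is its highest weight space. We refer to \cite{Jan} for these and the following standard facts.

\begin{lem}\label{simple}
Let $0\leq a,b<\ell-n$ and $M=L(a)\otimes L(b)$. Then $\T^j(qM)=0$ for all $j$, and $\dim\T^0(M)\leq\delta_{a,b}$.
\end{lem}
\begin{proof}
Graded $H$-modules are modules over $B_r\mathbb G_m$, where $B_r$ is the $r$-th Frobenius kernel of the Borel subgroup and $\mathbb G_m$ is the maximal torus. Induction to $G_r\mathbb G_m$ is exact. It takes $q^{1+2s\ell}\kk$ to the Steinberg module $L(\ell-1)$ tensored with a character, and this module is injective \cite[II.9 and II.10.2]{Jan}. By the tensor identity, $\Ext^j_H(\kk,q^{1+2s\ell}M)=0$ for $j>0$. This proves the first claim.

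For $0\leq e\leq p-2$ let $J_e$ be the $(r-1)$-st Frobenius twist of $L(e)$. It is a $W$-module with one Jordan block, in degrees from $-en$ to $en$. Write $a=a'+na''$ and $b=b'+nb''$ with $a',b'<n$. Steinberg's tensor product theorem gives $L(a)=L(a')\otimes J_{a''}$, and likewise for $b$. Take the Hochschild--Serre spectral sequence of $H'\subset H$ and pass to the limit along $y$, which comes from $W$. We get
\begin{equation*}
\dim\T^0(M)\leq\sum_{j\geq0}\dim\widehat{\Ext}{}_W^{-j}\bigl(\kk,\,X^j\otimes J_{a''}\otimes J_{b''}\bigr),\qquad X^j=\EXT^j_{H'}(L(a'),L(b')),
\end{equation*}
where the hat denotes Tate cohomology. The module $J_{a''}\otimes J_{b''}$ is a sum of free modules and modules $J_e$, and $J_0$ occurs $\delta_{a'',b''}$ times \cite[Section 2.1]{KQ}. Filter $X^j$ by modules $q^c\kk$. The periodic resolution shows that $\widehat{\Ext}{}_W^{-j}(\kk,q^cJ_e)$ is $\kk$ if
\begin{equation*}
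c=-(jp+e)n\ \text{ with $j$ even},\qquad\text{or}\qquad c=-(jp+p-2-e)n\ \text{ with $j$ odd},
\end{equation*}
and is zero otherwise. So only multiples $c$ of $n$ with $c\leq-jpn$ contribute. By the resolution in Lemma \ref{bounds}, $X^j$ lives in degrees at least $-a'-b'-jn>-(j+2)n$. This leaves two cases.

The first is $j=1$, $c=-2n$. By self-duality we may assume $a'\geq b'$. The first syzygy of $L(a')$ lies in $q^{-a'}H'$, so in degrees at most $2n-2-a'$. A map of degree $-2n$ from it to $L(b')$ is therefore zero.

The second is $j=0$, $c\leq0$. A non-zero map $L(a')\to L(b')$ of degree $c$ does not kill the generator, and its image contains the socle. Hence $a'\leq b'+c$ and $b'\leq a'+c$. So $c=0$, $a'=b'$, the map is a scalar, and $e=0$. The second claim follows.
\end{proof}

\subsection{Derived categories}

An \emph{$H$-algebra} $A$ is an algebra in the category of $H$-modules. Let $\D(A,H)$ be its hopfological derived category \cite{Kh,Qi}. The objects are equivariant left $A$-modules, and a module is zero if it is free over $H$. Short exact sequences give triangles, the stable category of $H$ acts by tensor product, and the shifts of $A$ are compact generators. The group $\Hom(A,M)$ is the group of stable maps $\kk\to M$.

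\begin{defn}
Let $\D(A)$ be the Verdier quotient of $\D(A,H)$ by the acyclic modules. Let $\D^c(A)$ be its subcategory of compact objects and $K_0(A)$ the Grothendieck group of $\D^c(A)$.
\end{defn}

Let $\Omega$ be the homotopy colimit of $\kk\to q^{2\ell}\kk[2]\to\cdots$ along $y$ in the stable category. Then $\T^j(M)$ is the group of stable maps $\kk\to\Omega\otimes M[j]$. So $M$ is acyclic if and only if $\Omega\otimes M$ is stably zero. In particular, acyclic modules are closed under direct sums and under tensoring with any module.

By \eqref{y} the fibre of $\kk\to\Omega$ is built from shifts of $W$, and $W$ is acyclic. It follows that $\Omega\otimes-$ is the localization of $\D(A,H)$ away from the compact objects $q^wA\otimes W$. Therefore the shifts of $A$ are compact generators of $\D(A)$, and
\begin{equation}\label{homs}
\Hom_{\D(A)}(Ae\otimes V,M[j])=\T^j(V^*\otimes eM)
\end{equation}
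for an invariant idempotent $e$ and a finite-dimensional $H$-module $V$. By \cite[Theorem 2.1]{Nee}, $\D^c(A)$ is the idempotent completion of the quotient of the compact part of $\D(A,H)$ by the objects $q^wA\otimes W$. Since these objects vanish, $K_0(A)$ is an $\OO$-module.

The same definitions apply to categories enriched in $H$-modules, with the representable modules as generators. For a 2-category we take the sum of the groups $K_0$ of the hom categories. Horizontal composition makes this sum an $\OO$-algebra.

\subsection{Symmetric polynomials}

Let $\bH$ act on $\kk[z_1,\dots,z_b]$ by $g_t(z_j)=z_j/(1-tz_j)$. Let $S_b$ be the subalgebra of symmetric polynomials, with elementary symmetric polynomials $\se_1,\dots,\se_b$. Let $S_\infty$ be the algebra of symmetric functions. In this subsection $D$ is a finite tensor product of algebras $S_b$ with $0\leq b\leq\infty$, and $D_+$ is its ideal of elements of positive degree. For $r=1$ the next lemma is contained in \cite[Section 2]{EQ2}.

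\begin{lem}\label{sym}
\begin{enumerate}
\item If all factors of $D$ have $b<\ell$, then $D_+$ is acyclic.
\item In general $D_+$ has a finite filtration in which every subquotient is acyclic or lives in degrees at least $2\ell^2$.
\item For $\ell\leq b<\infty$ there is an ungraded $H$-linear algebra map $S_b\to\kk$ with $\se_\ell\mapsto1$.
\end{enumerate}
\end{lem}
\begin{proof}
We first show that $\se_bS_b$ is acyclic if $b$ is a power of $p$ dividing $n$. This module is the space $N$ of symmetric tensors in $(z\kk[z])^{\otimes b}$. Put $u=1/z$, so that $g_t(u)=u-t$. Each span of $z^{s\ell+1},\dots,z^{s\ell+\ell}$ is $H$-stable and isomorphic to a shift of $\kk[u]/(u^\ell)$. Thus symmetric polynomials in $u_1,\dots,u_b$ act equivariantly on $N$. The ideal $I$ generated by $\se_1(u),\dots,\se_{b-1}(u)$ acts nilpotently. It is stable because $\binom bj=0$ in $\kk$ for $0<j<b$. Modulo $I$, the element $Y=\se_b(u)^{n/b}$ satisfies $g_t(Y)=Y+(-t)^n$. So $dY-Yd=\pm1$ on each $I^jN/I^{j+1}N$. There $dv=0$ implies $v=\pm d^{p-1}Y^{p-1}v$. Hence these layers are free over $\kk[d]/(d^p)$, and Lemma \ref{bounds} applies.

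Now let $b$ be any number not divisible by $\ell$, and let $b'$ be the largest power of $p$ dividing $b$. The index $\binom b{b'}$ is prime to $p$. So $\se_bS_b$ is a direct summand of $\se_{b'}S_{b'}\otimes\se_{b-b'}S_{b-b'}$, and it is acyclic. Next, $\se_b^cS_b/\se_b^{c+1}S_b$ is a shift of $\se_{b-1}^cS_{b-1}$. By induction on $c$, the module $\se_b^cS_b$ is acyclic whenever $c\geq1$ is at most the remainder of $b$ modulo $\ell$. Consequently $\se_bS_b/\se_b^\ell S_b$ is acyclic when $\ell$ divides $b$.

The ideal $(S_b)_+$ is filtered by the modules $\se_cS_c$ with $1\leq c\leq b$, and the kernel of $S_\infty\to S_b$ lives in degrees greater than $2b$. This proves (1) and (2) for one factor. The general case follows by taking tensor products.

For (3), evaluate at the point with $\ell$ coordinates $1$ and all others $0$. The polynomial $P(v)=\prod_j(1+z_jv)$ satisfies $g_tP(v)=P(v-t)/P(-t)$. At this point $P(v)=1+v^\ell$, which is unchanged modulo $t^\ell$.
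\end{proof}

\begin{prop}\label{KD}
The abelian group $K_0(D)$ is generated by $2(\ell-n)$ elements.
\end{prop}
\begin{proof}
Consider the non-zero objects among
\begin{equation}\label{smc}
D\otimes L(a),\qquad qD\otimes L(a)[1],\qquad 0\leq a<\ell-n.
\end{equation}
We claim that they have no negative extensions, that each has endomorphism ring $\kk$, and that there are no maps between different ones. Put $M=L(a)\otimes L(b)$. By \eqref{homs}, the groups in question are
\begin{equation*}
\T^j(D\otimes M),\qquad\T^{j+1}(qD\otimes M),\qquad\T^{j-1}(q^{-1}D\otimes M)\qquad(j\leq0).
\end{equation*}
We have $D=\kk\oplus D_+$. Each subquotient of $D_+$ in Lemma \ref{sym} (2) which is not acyclic gives here a module in degrees greater than $2\ell^2-2\ell\geq2\ell$. On such a module $\T^i$ vanishes for $i\leq2$, by periodicity and Lemma \ref{bounds} (2). So we may replace $D$ by $\kk$. The claim now follows from Lemma \ref{bounds} (3) and Lemma \ref{simple}.

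A family with these properties is the set of simple objects in the heart of a bounded t-structure on the triangulated subcategory it generates (see \cite[1.3.14]{BBD} and \cite{KY}). That subcategory is therefore idempotent complete \cite{LC}. The extreme weight spaces of $L(a)$ are one-dimensional, so by induction on $a$ the subcategory contains $q^wD$ for $-(\ell-n)<w\leq\ell-n$. The vanishing of $q^wD\otimes W$ gives all other shifts of $D$. Hence it is the whole of $\D^c(D)$, and the objects \eqref{smc} generate $K_0(D)$.
\end{proof}

\subsection{Tools for computing the Grothendieck group}

\begin{defn}
An invariant idempotent $e$ of an $H$-algebra $A$ is \emph{stratifying} if $AeA$ lies in the localizing subcategory of $\D(A)$ generated by the shifts of $Ae$.

A \emph{list of strata} of $A$ is defined recursively. It is either the one-term list $A$, or the concatenation of lists of strata of $eAe$ and $A/AeA$ for a stratifying $e$. Zero algebras are omitted.
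\end{defn}

Central invariant idempotents are stratifying. If $e$ is stratifying in $A$, then so is $e\otimes1$ in $A\otimes A'$, because $-\otimes A'$ preserves sums and acyclicity. So the tensor products of strata of $A$ and $A'$ form a list of strata of $A\otimes A'$.

\begin{defn}
Consider an $H$-algebra $\END_\kk(V)\otimes D$, where $V\neq0$ is a finite-dimensional $H$-module and $D$ is as in the previous subsection. We call it \emph{full} if $V$ has a direct summand of dimension prime to $p$, and \emph{null} if $\END_\kk(V)$ is acyclic.
\end{defn}

A tensor product of such algebras is full if all factors are full, and null if some factor is null. We write $K_0^\oplus(A)$ for the split Grothendieck group of finitely generated graded projective $A$-modules, with no action of $H$.

\begin{prop}\label{tool}
Let $A$ be an $H$-algebra which is bounded below and finite-dimensional in each degree. Assume that it has a list of strata, of which $N$ are full and the others null.
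\begin{enumerate}
\item The abelian group $K_0(A)$ is generated by $2(\ell-n)N$ elements.
\item There is an $\OO$-linear map $\chi\colon K_0(A)\to\OO\otimes_{\Z[q,q^{-1}]}K_0^\oplus(A)$ with $\chi[Ae]=[Ae]$ for all invariant idempotents $e$.
\item Let $\psi$ be an $\OO$-linear map from $K_0(A)$ to a free $\OO$-module. If its image contains $N$ elements of a basis, then $\psi$ is an isomorphism onto their span.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $e$ be stratifying, and let $\mathcal L$ be the localizing subcategory generated by the shifts of $Ae$. By \eqref{homs}, the functor $M\mapsto eM$ is an equivalence $\mathcal L\to\D(eAe)$, and $\mathcal L^\perp$ consists of the $M$ with $eM$ acyclic. For such $M$ we have $\Hom(A/AeA,M)=\Hom(A,M)$, since $AeA\in\mathcal L$. So restriction is an equivalence $\D(A/AeA)\to\mathcal L^\perp$. By \cite[Theorem 2.1]{Nee}, the quotient $\D^c(A)/\D^c(eAe)$ is dense in $\D^c(A/AeA)$. A dense subcategory induces an injection on Grothendieck groups \cite{Tho}. Hence
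\begin{equation*}
K_0(eAe)\to K_0(A)\to K_0(A/AeA)
\end{equation*}
is exact in the middle, and the minimal number of generators is subadditive.

A null stratum has zero derived category. For a full stratum, $\kk$ is a summand of $V^*\otimes V$, so the Morita equivalence $M\mapsto V\otimes M$ preserves and reflects acyclicity. The derived category is then $\D(D)$, and Proposition \ref{KD} applies.

(2) Every graded simple $A$-module $L$ is finite-dimensional. We claim that it admits an equivariant structure and has endomorphism ring $\kk$. For a stratum, $L$ is a shift of $V$. In the inductive step, $L$ is either a module over $A/AeA$ or the image of the equivariant map $Ae\otimes_{eAe}eL\to\HOM_{eAe}(eA,eL)$. This proves the claim.

Apply the derived functor of $\HOM_A(-,L)$ to compact objects of $\D(A,H)$, and restrict the result to $\kk[d]/(d^p)$. We obtain an exact functor to the stable category of finite-dimensional $\kk[d]/(d^p)$-modules. That category is idempotent complete and has Grothendieck group $\OO$. The functor kills $q^wA\otimes W$, so it is defined on $\D^c(A)$. Let $c_L(X)\in\OO$ be the class of its value on $X$, with $q$ replaced by $q^{-1}$. Put $\chi[X]=\sum_Lc_L(X)[P_L]$, where $L$ runs over the simple modules up to shift and $P_L$ is the projective cover.

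(3) The span is a direct summand of rank $2(\ell-n)N$ over $\Z$. By (1), $K_0(A)$ must be free of this rank and $\psi$ must be injective. The image contains a direct summand of the same rank, so it equals that summand.
\end{proof}

\section{The quantum group}

Fix a Dynkin diagram of type ADE with vertex set $I$, simple roots $\alpha_i$ and Cartan matrix $(i\cdot j)$. For a weight $\lambda$ put $\lambda_i=\lambda\cdot\alpha_i$. We follow \cite{Lus}.

\subsection{Integral forms}

Let $\mathcal A=\Z[q,q^{-1}]$. Lusztig's idempotented form $\dot{\mathbf U}_{\mathcal A}$ is generated by the divided powers $E_i^{(a)}1_\lambda$ and $F_i^{(a)}1_\lambda$. Let $\mathbf U^+_{\mathcal A}$ be the algebra generated by the $E_i^{(a)}$, and let $x\mapsto x^-$ be the anti-homomorphism $E_i^{(a)}\mapsto F_i^{(a)}$. As $x$ and $x'$ run over a homogeneous basis of $\mathbf U^+_{\mathcal A}$, the elements $x\,x'^-1_\lambda$ form a basis of $\dot{\mathbf U}_{\mathcal A}$ \cite[23.2]{Lus}.

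Let $\dot{\mathbf U}_\OO$ and $\mathbf U^+_\OO$ be obtained by extending scalars to $\OO$. The \emph{small quantum group} $\dot{\mathbf u}_\OO$ and its positive part $\mathbf u^+_\OO$ are the subalgebras generated by the divided powers with $a<\ell$. For $\ell=p$ the quantum integers $[a]$ with $0<a<\ell$ are units in $\OO$, and the generators with $a\leq1$ suffice.

\subsection{The PBW basis}

A reduced expression of the longest element of the Weyl group gives a convex order $\beta_1<\dots<\beta_N$ on the positive roots, and root vectors $E_{\beta_k}$. A \emph{Kostant partition} of $\nu$ is a tuple $\bm=(m_1,\dots,m_N)$ of non-negative integers with $\sum m_k\beta_k=\nu$. The monomials $E_\bm=E_{\beta_N}^{(m_N)}\cdots E_{\beta_1}^{(m_1)}$ form a basis of $\mathbf U^+_{\mathcal A}$. We call $\bm$ \emph{small} if all $m_k<\ell$.

We use convexity in the following form \cite[Section 2]{BKM}. If a sum of positive roots $\leq\alpha$ equals a sum of positive roots $\geq\alpha$, then every root in both sums is $\alpha$.

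\begin{lem}\label{small}
If $\bm$ is small, then $E_\bm$ is an $\mathcal A$-linear combination of products of the $E_i^{(a)}$ with $a<\ell$.
\end{lem}
\begin{proof}
Let $X\subset\mathbf U^+_{\mathcal A}$ be the span of these products. The divided powers with $a<\ell$ generate a subalgebra of $\dot{\mathbf U}_{\mathcal A}$. By the commutation formulas it is spanned by the $x\,x'^-1_\lambda$ with $x,x'\in X$. It is stable under the braid group, by the formulas of \cite[37.1.3]{Lus} in the simply-laced case. So it contains $E_{\beta_k}^{(a)}1_\lambda$ for $a<\ell$. Taking the component in which $x'$ has weight $0$, we get $E_{\beta_k}^{(a)}\in X$.
\end{proof}

\section{The 2-category $\U$}

\subsection{Definition}

We use Rouquier's presentation \cite{Rou}, which by \cite{Br} is equivalent to the diagrammatic one. It is defined over $\Z$. Fix an orientation of the Dynkin diagram. The objects of $\U$ are the weights. The 1-morphisms are generated by $\E_i\one_\lambda$ and $\F_i\one_\lambda$. The generating 2-morphisms are
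\begin{equation*}
x\colon\E_i\to\E_i,\qquad\tau\colon\E_i\E_j\to\E_j\E_i,\qquad\eta\colon\one_\lambda\to\F_i\E_i\one_\lambda,\qquad\eps\colon\E_i\F_i\one_\lambda\to\one_\lambda,
\end{equation*}
of degrees $2$, $-i\cdot j$, $1+\lambda_i$ and $1-\lambda_i$. We write $x_s$ for the dot on the $s$-th strand from the left. The relations are as follows.
\begin{enumerate}
\item The maps $\eta$ and $\eps$ satisfy the zigzag identities.
\item The maps $x$ and $\tau$ satisfy the relations of the KLR algebras $R(\nu)$. In particular $\tau x_1-x_2\tau=x_1\tau-\tau x_2=\delta_{i,j}$. For adjacent $i$ and $j$ we have $\tau^2=\pm(x_1-x_2)$, with the sign given by the orientation.
\item Let $\sigma=(\F_i\E_j\eps)(\F_i\tau\F_i)(\eta\E_j\F_i)\colon\E_j\F_i\one_\lambda\to\F_i\E_j\one_\lambda$. It is made invertible for $i\neq j$. For $i=j$ and $c=\lambda_i$ we invert
\begin{align*}
(\sigma,\eps,\eps x,\dots,\eps x^{c-1})&\colon\E_i\F_i\one_\lambda\to\F_i\E_i\one_\lambda\oplus\one_\lambda^{\oplus c}&&\text{if }c\geq0,\\
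(\sigma,\eta,x\eta,\dots,x^{-c-1}\eta)&\colon\E_i\F_i\one_\lambda\oplus\one_\lambda^{\oplus-c}\to\F_i\E_i\one_\lambda&&\text{if }c\leq0.
\end{align*}
\end{enumerate}
Dots next to $\sigma$, $\eta$ and $\eps$ are on the upward strand. Relation 2 gives $x\sigma-\sigma x=\delta_{i,j}\eta\eps$. The mates $x^*$ and $\tau^*$ define an action of $R(\nu)$ on downward strands, \emph{numbered from right to left}.

We need the following theorem of \cite{KL3,Web}.

\begin{thm}\label{basis}
The ring $\END(\one_\lambda)$ is a polynomial ring on dotted bubbles $h_{i,m}$ of degree $2m$, for $i\in I$ and $m\geq1$. Each space of 2-morphisms is free over it, with the following basis. For every matching of the endpoints which respects colours and orientations, choose one diagram in which no strand crosses itself and no two strands cross twice, and put any number of dots at one chosen place on each strand. Over a field, the split Grothendieck ring of the Karoubi envelope of $\U$ is $\dot{\mathbf U}_{\mathcal A}$.
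\end{thm}

We identify a 1-morphism $X$ with the left module $\HOM(X,-)$, and normalize the last isomorphism so that $q$ is the upward shift of modules.

\subsection{The action of $\bH$}

Put
\begin{gather*}
g_t(x)=\frac x{1-tx},\qquad g_t(\eta)=(1-tx)^{-\lambda_i-1}\eta,\qquad g_t(\eps)=\eps(1-tx)^{\lambda_i-1},\\
g_t(\tau)=(1-tx_2)\,\tau\,(1-tx_1)\ \text{ if }i=j,\qquad g_t(\tau)=\tau\,(1-tx_1)^{i\cdot j}\ \text{ if }i\neq j.
\end{gather*}
These formulas preserve relation 1. For relation 2, use the faithful polynomial representation of $R(\nu)$. In it $\tau$ is a divided difference for $i=j$, and otherwise a transposition, multiplied by $\pm(x_1-x_2)$ when there is an arrow $i\to j$. Let $\langle i,j\rangle$ be $\delta_{i,j}$ minus the number of arrows $i\to j$. On the component with colours $(i_1,i_2,\dots)$, substitute $x_s/(1-tx_s)$ for $x_s$ and then multiply by $\prod_{s'<s}(1-tx_s)^{\langle i_{s'},i_s\rangle}$. Conjugation by this operator gives the formulas above. Finally, the maps in relation 3 go to power series with invertible constant term.

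So $g_t$ is a 2-functor $\U\to\U[[t]]$ over $\Z$, and $g_sg_t=g_{s+t}$ because this holds on generators. Over $\kk$ we obtain an action of $\bH$. On $R(\nu)$ the derivation $\partial=\partial^{(1)}$ is the derivation $\partial_{-1}$ of \cite{KQ}. By Theorem \ref{basis} the integral form is torsion-free. Hence, for maps and direct summands defined over $\Z$, compatibility with $\partial$ implies compatibility with $\bH$.

In the same way, $x\mapsto x-t$ defines a 2-functor fixing $\tau$, $\eta$ and $\eps$. Let $\partial_-$ be its derivative. On generators one checks that $[\partial,\partial_-]$ is multiplication by the degree. So the Kostant form of $\mathfrak{sl}_2$ acts, with weight equal to degree.

\begin{lem}\label{formulas}
\begin{enumerate}
\item On $\E_j\F_i\one_\lambda$ we have $\partial\sigma=\delta_{i,j}\lambda_i\,\eta\eps$.
\item The action of $R(\nu)$ on downward strands is equivariant.
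\item $\END(\one_\lambda)\cong S_\infty^{\otimes I}$ as an $\bH$-algebra.
\end{enumerate}
\end{lem}
\begin{proof}
Put $a=i\cdot j$. In all cases $\partial\tau=-\frac a2(x_2\tau+\tau x_1)$.

(1) Let $\sigma'$ and $\sigma''$ be defined like $\sigma$, with $\tau x_1$ and $x_2\tau$ in place of $\tau$. Then $\sigma'-\sigma''=\delta_{i,j}\eta\eps$. The cup in $\sigma$ sits at the weight $\lambda-\alpha_i+\alpha_j$, so
\begin{equation*}
\partial\sigma=(\lambda_i-1+a)\sigma'+(1-\lambda_i)\sigma''-\tfrac a2(\sigma'+\sigma'')=(\lambda_i-1+\tfrac a2)(\sigma'-\sigma'').
\end{equation*}

(2) For $x^*$ the contributions of the cup and the cap cancel. For $\tau^*\colon\F_i\F_j\one_\lambda\to\F_j\F_i\one_\lambda$, number the strands from the left for the moment. The cups, the caps and the crossing give
\begin{align*}
\partial\tau^*={}&\bigl((\lambda_j-a-1)x_1^*+(\lambda_i-1)x_2^*\bigr)\tau^*-\tau^*\bigl((\lambda_i-a-1)x_1^*+(\lambda_j-1)x_2^*\bigr)\\
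&-\tfrac a2(x_2^*\tau^*+\tau^*x_1^*)\\
={}&-\tfrac a2(x_1^*\tau^*+\tau^*x_2^*).
\end{align*}
Here we used that dots slide through $\tau^*$ for $i\neq j$, and that $x_1^*+x_2^*$ does for $i=j$. With the numbering reversed, this is the formula for $\partial\tau$.

(3) Fix $i$, and put $c=\lambda_i$ and $h_m=h_{i,m}$. For $c\geq0$ we have $h_m=\eps x^{c-1+m}\eta'$, where $\eta'\colon\one_\lambda\to\E_i\F_i\one_\lambda$ is the other cup, normalized as follows. If $c>0$, then $\sigma\eta'=0$ and $\eps x^s\eta'=\delta_{s,c-1}$ for $0\leq s<c$. If $c=0$, then $\eta'=-\sigma^{-1}\eta$. We claim that
\begin{equation*}
\partial\eta'=x\eta'-\eta'h_1.
\end{equation*}
For $c>0$, both sides give $-\delta_{c,1}\eta$ when composed with $\sigma$, and $\delta_{s,c-2}$ when composed with $\eps x^s$. For $c=0$, use $\partial\sigma=0$ and $\sigma^{-1}x=x\sigma^{-1}+\sigma^{-1}\eta\eps\sigma^{-1}$.

For $c<0$ we have $h_m=\eps'x^{-c-1+m}\eta$, where $\eps'\sigma=0$ and $\eps'x^s\eta=\delta_{s,-c-1}$ for $0\leq s<-c$. The same test gives $\partial\eps'=\eps'x-h_1\eps'$. In all cases $\partial h_m=(m+1)h_{m+1}-h_1h_m$. This is the action of $\partial$ on the complete symmetric functions.
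\end{proof}

\subsection{Divided powers}

The algebra $R(a\alpha_i)$ is the nilHecke algebra $\END_{S_a}(P)$ of $P=\kk[x_1,\dots,x_a]$. We put $1\in P$ in degree $-a(a-1)/2$ and set
\begin{equation}\label{P}
g_t(1)=\prod_s(1-tx_s)^{s-1},\qquad\partial_-(1)=0.
\end{equation}
The dual right module $P^*=\HOM_{S_a}(P,S_a)$ is also free of rank one over the polynomials. Its generator is the longest divided difference $\theta$, and
\begin{equation}\label{Pdual}
g_t(\theta)=\theta\prod_s(1-tx_s)^{a-s}.
\end{equation}
The divided power $\E_i^{(a)}$ is the summand of $\E_i^a$ corresponding to $P$. Maps out of it and into it are obtained by tensoring with $P$ and $P^*$, so they inherit the actions above. We define $\F_i^{(a)}$ in the same way, using Lemma \ref{formulas} (2). All of this is defined over $\Z$.

The monomials of degree less than $s$ in each $x_s$ span an $\bH$-submodule $V_a\subset P$, and $P=S_a\otimes V_a$. Hence
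\begin{equation}\label{factorial}
\E_i^a\cong\E_i^{(a)}\otimes V_a^*,\qquad\F_i^a\cong\F_i^{(a)}\otimes V_a^*.
\end{equation}
The last tensor factor of $V_\ell$ is free over $H$, so $\E_i^\ell$ and $\F_i^\ell$ vanish in the derived category.

Let $\dU$ be the 2-category over $\kk$ whose 1-morphisms are the composites of divided powers. Let $\dU_\sm$ be the full sub-2-category on the composites with all exponents less than $\ell$. For $\ell=p$, the dimension $a!$ of $V_a$ is prime to $p$ for $a<\ell$, so $\dU_\sm$ and $\U$ have the same derived categories.

\subsection{The positive part}

From now on we treat the \emph{big} and the \emph{small} case together. A \emph{word} is a sequence $\bi=(i_1^{(a_1)},\dots,i_s^{(a_s)})$. In the small case we require all $a_j<\ell$. A word gives 1-morphisms $\E_\bi$ and $\F_\bi$, the latter read from right to left. It also gives an equivariant projective $R(\nu)$-module $P_\bi$, the induction product of the modules \eqref{P}, and a dual right module $P_\bi^*$. For an $R(\nu)$-module $X$ put $X_\bi=P_\bi^*\otimes_{R(\nu)}X$.

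Let $A(\nu)=\bigoplus_{\bi,\bj}(P_\bj)_\bi$, the sum over all words of weight $\nu$. It is an $\bH$-algebra with invariant idempotents $e_\bi$, and these algebras form the positive part of our 2-category. The functor $X\mapsto\bigoplus_\bi X_\bi$ is an equivalence from $R(\nu)$-modules to $A(\nu)$-modules, compatible with equivariant structures, with the induction product $\circ$ and with restriction. We use it as an identification. Acyclicity always refers to the $A(\nu)$-module.

\begin{lem}\label{mackey}
Let $\bi$ be a word of weight $\beta+\gamma$.
\begin{enumerate}
\item The module $\Res_{\beta,\gamma}P_\bi$ has a finite equivariant filtration with subquotients $P_\bj\boxtimes Q$.
\item The module $\Res_{\beta,\gamma}P^*_\bi$ has a finite equivariant filtration with subquotients $Q\boxtimes P^*_\bj$. So $(X\circ Y)_\bi$ has a functorial filtration with subquotients $(Q\otimes_{R(\beta)}X)\otimes Y_\bj$.
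\end{enumerate}
Here the $\bj$ are words and the $Q$ are finitely generated projective equivariant modules.
\end{lem}
\begin{proof}
Let $\tau_w$ be a reduced diagram for a permutation $w$, with bottom colours $i_1,i_2,\dots$. Modulo diagrams for smaller permutations,
\begin{equation}\label{twist}
g_t(\tau_w)\equiv\tau_w\prod_{s<s',\ w(s)>w(s')}(1-tx_s)^{i_s\cdot i_{s'}}.
\end{equation}
So the Mackey filtration \cite[Proposition 2.18]{KL1} is equivariant. Each of its layers is generated by a crossing of two blocks of strands. By \eqref{twist}, $g_t$ multiplies this generator by a central series in the dots of the block that runs from bottom left to top right. In (1) this block ends in the $\gamma$-part, and in (2) it starts in the $\beta$-part. In both cases the twist only affects $Q$.

By induction on the number of letters, it remains to treat $\bi=(i^{(a)})$. By \eqref{P}, the first $a'$ variables of $P$ form the module $P_{i^{(a')}}$ up to shift. By \eqref{Pdual}, the last $a'$ variables of $P^*$ form $P^*_{i^{(a')}}$ up to shift.
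\end{proof}

In particular, $X\circ Y$ is acyclic whenever $Y$ is. Next we recall the results of Brundan, Kleshchev and McNamara, which build on work of Kato and McNamara and hold over any field. Kostant partitions are ordered lexicographically, comparing $m_1$ first. This refines the order used in \cite{BKM}. A \emph{suffix} of a module $X$ is a weight $\gamma$ with $\Res_{\nu-\gamma,\gamma}X\neq0$, and a \emph{prefix} is defined likewise.

\begin{thm}[{\cite[Sections 2, 3 and Theorem 4.10]{BKM}}]\label{BKM}
For each positive root $\alpha$ there is an $R(\alpha)$-module $\Delta_\alpha$, with $\Delta_{\alpha_i}=\kk[x]$, such that the following hold.
\begin{enumerate}
\item We have $\END(\Delta_\alpha)=\kk[z]$ with $\deg z=2$, and $\Delta_\alpha$ is free of finite rank over this ring. The quotient $L_\alpha=\Delta_\alpha/z\Delta_\alpha$ is simple. Its prefixes are sums of roots $\leq\alpha$, and its suffixes are sums of roots $\geq\alpha$.
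\item If $\alpha$ is not simple, there are positive roots $\beta>\gamma$ with sum $\alpha$ and an exact sequence
\begin{equation*}
0\to q\Delta_\beta\circ\Delta_\gamma\xrightarrow{\,\varphi\,}\Delta_\gamma\circ\Delta_\beta\to\Delta_\alpha\to0.
\end{equation*}
\item The algebra $\END(\Delta_\alpha^{\circ b})$ is the nilHecke algebra on the endomorphisms $z_1,\dots,z_b$ of the factors. So $\Delta_\alpha^{\circ b}\cong\Delta_\alpha^{(b)}\otimes_{S_b}\kk[z_1,\dots,z_b]$ up to shift, where $\END(\Delta_\alpha^{(b)})=S_b$. The head of $\Delta_\alpha^{(b)}$ is a shift of $L_\alpha^{\circ b}$, and it pairs to $1$ with $E_\alpha^{(b)}\in\mathbf U^+_{\mathcal A}=\bigoplus_\nu K_0^\oplus(R(\nu))$.
\item The module $\Delta_\bm=\Delta_{\beta_N}^{(m_N)}\circ\dots\circ\Delta_{\beta_1}^{(m_1)}$ has a simple head $L_\bm$, and these are all simple modules up to shift. Its composition factors are shifts of $L_{\bm'}$ with $\bm'\leq\bm$.
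\item Every finitely generated projective module has a finite filtration by shifts of the $\Delta_\bm$, and $\EXT^1(\Delta_\bm,\Delta_{\bm'})=0$ unless $\bm'>\bm$.
\end{enumerate}
\end{thm}

\section{The result}

In the first two subsections we determine the action of $\bH$ on the root modules and on the algebras which will be the strata. In the third we stratify the positive part. The last two subsections treat the whole 2-category.

\subsection{Root modules}

We call an $\bH$-module \emph{free} if it is bounded below and free over every $H_j$. The basic example is $z\kk[z]$, in which $\partial^{(m)}z=z^{m+1}$. The tensor product of a free module with a module which is bounded below is free. Since $H_j$ is local and self-injective, the cokernel of an injection of free modules is free.

\begin{lem}\label{lift}
Let $M\to M'$ be a surjection of $\bH$-modules with free kernel. Every $\bH$-linear map from a finite-dimensional module $V$ to $M'$ lifts uniquely to $M$.
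\end{lem}
\begin{proof}
The kernel $K$ is injective over $H_j$, so an $H_j$-linear lift exists. The $H_j$-socle of $K$ lies at least $2(p^j-1)$ above the lowest degree of $K$. So $\Hom_{H_j}(V,K)=0$ for large $j$. The lifts for all large $j$ are therefore unique, and they coincide.
\end{proof}

\begin{prop}\label{root}
Each $\Delta_\alpha$ has an $\bH$-equivariant structure with $g_t(z)=z/(1-tz)$ such that, for every word $\bi$,
\begin{equation*}
(\Delta_\alpha)_\bi\cong(L_\alpha)_\bi\otimes z\kk[z]
\end{equation*}
as an equivariant $\kk[z]$-module, up to shift.
\end{prop}
\begin{proof}
We use induction on the height of $\alpha$. For a simple root we identify $\Delta_\alpha$ with a shift of $x\kk[x]$. Otherwise take $\beta$, $\gamma$ and $\varphi$ from Theorem \ref{BKM} (2).

In each Mackey layer of $\Res_{\beta,\gamma}(\Delta_\gamma\circ\Delta_\beta)$, a prefix of $\Delta_\gamma$ equals a suffix of $\Delta_\beta$. By convexity both are $0$. So only the layer in which the two factors cross completely survives, and it is $q\Delta_\beta\boxtimes\Delta_\gamma$. By Theorem \ref{BKM} (1), the map $\varphi$ is adjoint to a scalar multiple of this identification. In particular, $\varphi$ commutes with the endomorphisms $z_\beta$ and $z_\gamma$ of the factors.

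Let $u(t)$ be the central series over $R(\gamma)$ which equals $\prod_s(1-tx_s)^{\beta\cdot\alpha_{i_s}}$ on the colours $(i_1,i_2,\dots)$. It satisfies $u(s+t)=u(s)g_s(u(t))$. So $u(t)^{-1}g_t$ is another equivariant structure on $\Delta_\gamma$, which we denote by $\Delta_\gamma'$. By \eqref{twist}, the map
\begin{equation*}
\varphi\colon q\Delta_\beta\circ\Delta_\gamma\to\Delta'_\gamma\circ\Delta_\beta
\end{equation*}
is equivariant. We give $\Delta_\alpha$ the structure of its cokernel. On both sides the \emph{right} factor is untwisted. By induction and Lemma \ref{mackey} (2), the word spaces of both sides are free. Hence $(\Delta_\alpha)_\bi$ is free.

The endomorphisms $z_\beta$ and $z_\gamma$ descend to $\Delta_\alpha$, and $g_t$ acts on each by $z\mapsto z/(1-tz)$. They do not both vanish, since $\Delta_\alpha$ is infinite-dimensional and finitely generated over $\kk[z_\beta,z_\gamma]$. We take a non-zero one as $z$.

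Finally let $M=(\Delta_\alpha)_\bi$. The module $z^{-1}M$ is equivariant because $g_t(z^{-1})=z^{-1}-t$. By Lemma \ref{lift} the surjection $z^{-1}M\to z^{-1}M/M$ splits. The quotient is a shift of $M/zM=(L_\alpha)_\bi$. Since $M$ is free over $\kk[z]$, the splitting gives the required isomorphism.
\end{proof}

\subsection{The algebras attached to one root}

Let $e_\gamma\in A(\nu)$ be the sum of the $e_\bi$ over all words which end with a word of weight $\gamma$. Then $e_\gamma X=\Res_{\nu-\gamma,\gamma}X$. Define quotient $\bH$-algebras
\begin{equation*}
B_k(\nu)=A(\nu)/(e_{c\beta_j}:j<k,\ c\geq1),\qquad B_{k,b}(\nu)=B_k(\nu)/(e_{c\beta_k}:c>b).
\end{equation*}
A suffix of $X\circ Y$ is a sum of suffixes of $X$ and of $Y$. Let $j$ be the first index with $m_j\neq0$. By convexity, the suffixes of $L_\bm$ are sums of roots $\geq\beta_j$, and the largest multiple of $\beta_j$ among them is $m_j\beta_j$. So the simple $B_{k,b}(\nu)$-modules are the $L_\bm$ with
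\begin{equation}\label{lower}
m_1=\dots=m_{k-1}=0,\qquad m_k\leq b.
\end{equation}
An idempotent which kills all graded simple modules is zero. Therefore all suffixes of $B_k(\nu)$-modules are sums of roots $\geq\beta_k$.

The set \eqref{lower} is an initial segment for the lexicographic order. By Theorem \ref{BKM} (5), we can arrange the filtration of $A(\nu)$ so that larger $\bm$ occur as submodules. By (4), the quotient $B_{k,b}(\nu)$ is then exactly the part of this filtration with $\bm$ as in \eqref{lower}.

Put $\alpha=\beta_k$ and $C_{k,b}=B_k(b\alpha)$. This algebra is a direct sum of shifts of $\Delta_\alpha^{(b)}$. Hence $C_{k,b}=\END_{S_b}(\Delta_\alpha^{(b)})$ is a matrix algebra over $S_b$.

\begin{prop}\label{cusp}
Let $V=\bigoplus_\bi(L_\alpha^{\circ b})_\bi$. There is an isomorphism of $\bH$-algebras
\begin{equation*}
C_{k,b}\cong\END_\kk(V)\otimes S_b.
\end{equation*}
This algebra is null in the small case when $b\geq\ell$, and it is full in all other cases.
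\end{prop}
\begin{proof}
Write $C=C_{k,b}$, $S=S_b$, $\Pol=\kk[z_1,\dots,z_b]$ and $Y=\bigoplus_\bi(\Delta_\alpha^{\circ b})_\bi$. The algebra $C$ acts faithfully on $Y$, with its centre $S$ acting through $\Pol$. So $\bH$ acts on $S$ in the standard way. By Theorem \ref{BKM} (3), we have $C\otimes_S\Pol=\END_{\Pol}(Y)$ equivariantly. Setting all $z_j$ to zero gives a surjection
\begin{equation*}
\pi\colon C\otimes_S\Pol\to C/S_+C=\END_\kk(V).
\end{equation*}

We claim that $\ker\pi$ is free. By Lemma \ref{mackey} (2) and Proposition \ref{root}, $Y$ is filtered by equivariant $\Pol$-modules $Y'\otimes z_b\kk[z_b]$, where $Y'$ is free of finite rank over $\kk[z_1,\dots,z_{b-1}]$. So $\END_{\Pol}(Y)$ is filtered by modules $Y''\otimes\kk[z_b]$, with $Y''$ of the same kind. The ideal $\Pol_+$ is filtered by the modules $z_j\kk[z_j,\dots,z_b]$. As an equivariant $S$-module, each of these is isomorphic to $Z_j=z_b\kk[z_j,\dots,z_b]$, by a transposition of variables. Now $C\otimes_SZ_j=\END_{\Pol}(Y)\otimes_{\Pol}Z_j$ is filtered by modules with a tensor factor $z_b\kk[z_b]$. This proves the claim.

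By Lemma \ref{lift}, $\pi$ has a unique $\bH$-linear section $\iota$. Uniqueness of lifts, applied to the unit and the multiplication of $\END_\kk(V)$, shows that $\iota$ is an algebra map. The symmetric group acts on the factor $\Pol$ and commutes with $\bH$ and $\pi$. So uniqueness also shows that the image of $\iota$ lies in the invariants, which are $C$. The resulting map $\END_\kk(V)\otimes S\to C$ of free $S$-modules is an isomorphism modulo $S_+$, hence an isomorphism.

In the big case, or if $b<\ell$, the element $E_\alpha^{(b)}$ is a combination of the classes $[P_\bi]$, by Lemma \ref{small}. Pair it with the head of $\Delta_\alpha^{(b)}$ and put $q=1$. We find that $1$ is an integer combination of the dimensions of the spaces $(L_\alpha^{\circ b})_\bi$. One of these is prime to $p$, so $C$ is full.

It remains to treat the small case with $b\geq\ell$. The algebra $S$ is finite over the image of the centre $Z$ of $R(b\alpha)$, which consists of symmetric polynomials in the dots. So $\se_\ell^m=\sum_jc_js_j$ for some $m$, with $c_j\in Z_+$ and $s_j\in S$. Thus
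\begin{equation*}
\zeta:=\se_\ell^{m\ell}=\sum_jc_j^\ell s_j^\ell,
\end{equation*}
and all these $\ell$-th powers are $H$-invariant. Let $\bi$ be a word with exponents $a_1,a_2,\dots$, and put $D=\bigotimes_jS_{a_j}$. Then $Z_+$ acts on $e_\bi C$ through $D_+$. Multiplication by $c_j^\ell$ therefore factors through $D_+\otimes e_\bi C$, which is acyclic by Lemma \ref{sym} (1). So multiplication by $\zeta$ on $C$ is zero in $\D(\kk)$. But by Lemma \ref{sym} (3), the map $\END_\kk(V)\to C$, $v\mapsto v\otimes\zeta$, is a split injection of $H$-modules. Hence $\END_\kk(V)$ is acyclic.
\end{proof}

\subsection{Stratification of the positive part}

\begin{prop}\label{strata}
The algebras $C_\bm=C_{N,m_N}\otimes\dots\otimes C_{1,m_1}$, where $\bm$ runs over the Kostant partitions of $\nu$, form a list of strata of $A(\nu)$.
\end{prop}
\begin{proof}
Fix $k$ and $b\geq1$, and put
\begin{equation*}
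B=B_{k,b}(\nu),\qquad e=e_{b\beta_k},\qquad B'=B_{k+1}(\nu-b\beta_k),\qquad C=C_{k,b}.
\end{equation*}
We have $B/BeB=B_{k,b-1}(\nu)$ and $B_{k,0}(\nu)=B_{k+1}(\nu)$. Also $B_1(\nu)=A(\nu)$, while $B_{N+1}(\nu)=0$ for $\nu\neq0$. By descending induction on $k$, it is enough to show that $eBe=B'\otimes C$ and that $e$ is stratifying.

Let $X$ be a $B'\otimes C$-module. A suffix of $\Ind X$ has the form $\gamma'+\gamma''$, where $\gamma'$ is a sum of roots $>\beta_k$ and $\gamma''$ is a suffix of $C$. If it equals $c\beta_j$ with $j\leq k$ and $c\geq1$, then by convexity $j=k$, $\gamma'=0$ and $c\leq b$. So $\Ind X$ is a $B$-module and $e\Ind X=X$. Conversely, $eM$ is a $B'\otimes C$-module for every $B$-module $M$. Indeed, this says that certain idempotents vanish in $B$, and they kill the modules $\Delta_\bm$ with $\bm$ as in \eqref{lower}. Thus $\Ind$ is left adjoint to $M\mapsto eM$. It follows that
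\begin{equation*}
Be=\Ind(B'\otimes C),\qquad eBe=B'\otimes C,\qquad Be\otimes_{eBe}-=\Ind.
\end{equation*}
The same argument for right modules shows that $eB$ is obtained from $eA(\nu)$ by extending scalars to $B'\otimes C$.

The module $BeB$ is filtered by shifts of those $\Delta_\bm$ in \eqref{lower} which have $m_k=b$. For each of them the counit $\Ind(e\Delta_\bm)\to\Delta_\bm$ is an isomorphism. Since $\Ind$ is exact, the equivariant map $\Ind(eB)\to BeB$ is an isomorphism.

The filtration in Lemma \ref{mackey} (1) has projective subquotients, so it survives extension of scalars. Hence $eB$ is filtered by modules $B'e_\bj\boxtimes Q$, where $Q$ is an equivariant $C$-module. So $BeB$ is filtered by the modules $B'e_\bj\circ Q$.

The functor $Q\mapsto B'e_\bj\circ Q$ is exact, commutes with direct sums and with tensoring by $H$-modules, and preserves acyclicity by Lemma \ref{mackey} (2). So it defines an exact functor $\D(C)\to\D(B)$ which preserves sums. It takes the generator $C$ to a summand of $Be$. Its image therefore lies in the localizing subcategory generated by the shifts of $Be$, and so does $BeB$.
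\end{proof}

\begin{thm}\label{poz}
The $\OO$-algebra $\bigoplus_\nu K_0(A(\nu))$ is isomorphic to $\mathbf U^+_\OO$ in the big case and to $\mathbf u^+_\OO$ in the small case.
\end{thm}
\begin{proof}
By Propositions \ref{cusp} and \ref{strata}, Proposition \ref{tool} applies to $A(\nu)$. The full strata are indexed by all $\bm$ in the big case, and by the small $\bm$ in the small case. The map $\chi\colon K_0(A(\nu))\to\mathbf U^+_\OO$ sends $[P_\bi]$ to the monomial of the word $\bi$. By Lemma \ref{small}, the span of these monomials contains $E_\bm$ for each full stratum. By Proposition \ref{tool} (3), $\chi$ is an isomorphism onto this span. In particular the $[P_\bi]$ span $K_0(A(\nu))$. Since $P_\bi\circ P_\bj=P_{\bi\bj}$, the map $\chi$ is multiplicative.
\end{proof}

\subsection{Separating upward and downward strands}

We say that a 1-morphism is \emph{built from} a family if it is obtained from shifts of members of the family by finitely many uses of the two-out-of-three rule in equivariant short exact sequences of projective modules. Such sequences split when the action is forgotten. So this notion is compatible with horizontal composition. For $\mathfrak{sl}_2$ and the derivation $\partial$ alone, the next lemma was proved by a direct computation in \cite{EQ2}.

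\begin{lem}\label{order}
Every 1-morphism of $\dU$, respectively $\dU_\sm$, is built from the 1-morphisms $\E_\bi\F_\bj\one_\lambda$, where $\bi$ and $\bj$ are words.
\end{lem}
\begin{proof}
For $i\neq j$ the isomorphism $\E_j^a\F_i^b\to\F_i^b\E_j^a$ composed of crossings $\sigma$ is invariant, by Lemma \ref{formulas} (1). It commutes with both nilHecke algebras, so $\E_j^{(a)}\F_i^{(b)}\cong\F_i^{(b)}\E_j^{(a)}$ equivariantly. Now fix one colour, drop it from the notation, and put
\begin{equation*}
X_k=\E^{(a-k)}\F^{(b-k)}\one_\lambda,\qquad Y_k=\F^{(b-k)}\E^{(a-k)}\one_\lambda,\qquad0\leq k\leq\min(a,b).
\end{equation*}
It is enough to show that $Y_0$ is built from the $X_k$. The lemma then follows by induction on the total thickness and on the number of pairs of letters in the wrong order.

First let $a=b=1$ and $c=\lambda_i$. If $c\geq0$, the maps $\eps x^s$ with $s<c$ span a stable subspace. They generate a submodule of $X_0$ which is filtered by shifts of $\one_\lambda$ and contains $\partial\sigma=c\,\eta\eps$. By relation 3 the quotient is $Y_0$. If $c\leq0$, the maps $x^s\eta$ with $s<-c$ span a stable subspace. Composition with them maps $Y_0$ onto a module filtered by shifts of $\one_\lambda$. Composition with $\sigma$ identifies the kernel with $X_0$, equivariantly by Lemma \ref{formulas} (1).

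For general $a$ and $b$, assume first that $\lambda_i\geq b-a$. Then the $Y_k$ categorify canonical basis elements. The space $\HOM(Y_k,Y_{k'})$ is non-negatively graded, with degree $0$ part $\delta_{k,k'}\kk$, by \cite[Section 9]{Lau} and Theorem \ref{basis}. An $\bH$-invariant vector $v$ of degree $w>0$ in it satisfies $v=\partial^{(w)}\partial_-^{(w)}v=0$. So in the abelian category of $\bH$-equivariant modules, the shifts of the $Y_k$ have endomorphism ring $\kk$ and no maps between different ones. By \cite[1.2]{Rin}, the class $\mathcal W$ of modules with a finite filtration by them is closed under kernels, cokernels and extensions.

By \eqref{factorial}, $\mathcal W$ contains all $\F^{b-k}\E^{a-k}\one_\lambda$. By the case $a=b=1$ it then contains $\E^a\F^b\one_\lambda=X_0\otimes V$, where $V=V_a^*\otimes V_b^*$. Choose an invariant line in $V$, and let $V'$ be the quotient. Up to shifts, $X_0$ is the kernel of the composite
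\begin{equation*}
X_0\otimes V\to X_0\otimes V'\hookrightarrow X_0\otimes V\otimes V'.
\end{equation*}
Hence $X_0\in\mathcal W$. By the commutation formula in $\dot{\mathbf U}_{\mathcal A}$, the module $Y_0$ occurs exactly once in the filtration of $X_0$. By induction on $\min(a,b)$, it is built from the $X_k$.

If $\lambda_i\leq b-a$, the same argument with the $X_k$ and $Y_k$ exchanged shows that $Y_0$ is filtered by shifts of the $X_k$.
\end{proof}

\subsection{Stratification of the hom categories and the final proof}

Fix weights $\lambda$, $\mu$ and an integer $h\geq0$. The \emph{level} of a 1-morphism $\E_\bi\F_\bj\one_\lambda\colon\lambda\to\mu$ is the height of the weight of $\bj$. Let $A^h$ be the endomorphism algebra of the sum of all such 1-morphisms of level at most $h$. Put $\Lambda=\END(\one_\lambda)$. The filtration used below is the standard one by the number of through strands; compare \cite{Br2}.

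\begin{prop}\label{strata2}
The algebras $A(\beta)\otimes A(\gamma)\otimes\Lambda$, where $\beta-\gamma=\mu-\lambda$ and $\gamma$ has height at most $h$, form a list of strata of $A^h$.
\end{prop}
\begin{proof}
Let $f_s$ be the sum of the identities of the 1-morphisms of level $s$. Put $B=A^h/(f_0,\dots,f_{s-1})$ and $e=f_s$. We have to identify $eBe$ and show that $e$ is stratifying.

For statements which do not involve $\bH$, Morita equivalence allows us to use only strands of thickness one. We choose each basis diagram of Theorem \ref{basis} as a composite of three parts. The bottom part consists of caps $\eps$, with through strands that carry no dots and do not cross each other. The middle part is a basis element of $R(\beta)\otimes R(\gamma)\otimes\Lambda$. The top part consists of cups in the same way.

The ideal $(f_0,\dots,f_s)$ is spanned by the basis elements with at most $s$ downward through strands. This follows by induction on $s$. Modulo $(f_0,\dots,f_{s-1})$, a map into level $s$ needs no cups and a map out of level $s$ needs no caps. So a composite of two such maps is again in the chosen form.

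Consequently $eBe$ is the product of the algebras $A(\beta)\otimes A(\gamma)\otimes\Lambda$ with $\gamma$ of height $s$. This identification is equivariant by Lemma \ref{formulas} (2). Moreover, the multiplication map $Be\otimes_{eBe}eB\to BeB$ is bijective.

Now take $X=\E_\bi\F_\bj\one_\lambda$, with $\bi$ of weight $\beta+\kappa$ and $\bj$ of weight $\gamma+\kappa$. Let $N_\kappa$ be the span of the nested caps of total weight $\kappa$ at the weight $\lambda-\gamma$, composed with dots and crossings. It is a right module over $R(\kappa)\otimes R(\kappa)$, and it is identified with $R(\kappa)$ by adjunction. It is stable under $\bH$, because $g_t(\eps)$ contains no bubbles. The caps join the last letters of the two words. So by the basis above, composition identifies the $(\beta,\gamma)$-component of $eBe_X$ with
\begin{equation*}
\Bigl(N_\kappa\otimes_{R(\kappa)\otimes R(\kappa)}\bigl(\Res_{\beta,\kappa}P_\bi\boxtimes\Res_{\gamma,\kappa}P_\bj\bigr)\Bigr)\otimes\Lambda,
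\end{equation*}
and this identification is equivariant. By Lemma \ref{mackey} (1), this module has a finite filtration with subquotients
\begin{equation*}
(P_{\bi'}\boxtimes P_{\bj'}\boxtimes\Lambda)\otimes M,
\end{equation*}
where $\bi'$ and $\bj'$ are words and $M$ is an $\bH$-module on which $eBe$ does not act. These subquotients are projective over $eBe$. Hence $BeB=Be\otimes_{eBe}eB$ is filtered by summands of modules $Be\otimes M$. Such modules lie in the localizing subcategory generated by the shifts of $Be$, so $e$ is stratifying.
\end{proof}

\begin{thm}\label{Final}
There are isomorphisms of $\OO$-algebras
\begin{equation*}
K_0(\dU)\cong\dot{\mathbf U}_\OO,\qquad K_0(\dU_\sm)\cong\dot{\mathbf u}_\OO,
\end{equation*}
which send $[\E_i^{(a)}\one_\lambda]$ to $E_i^{(a)}1_\lambda$ and $[\F_i^{(a)}\one_\lambda]$ to $F_i^{(a)}1_\lambda$.
\end{thm}
\begin{proof}
By Propositions \ref{strata} and \ref{strata2}, the algebra $A^h$ has strata $C_\bm\otimes C_{\bm'}\otimes\Lambda$. Here $\bm$ and $\bm'$ run over the Kostant partitions of the weights $\beta$ and $\gamma$ of Proposition \ref{strata2}. By Proposition \ref{cusp} and Lemma \ref{formulas} (3), all these strata are full in the big case. In the small case a stratum is full if $\bm$ and $\bm'$ are both small, and null otherwise.

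Proposition \ref{tool} (2) and Theorem \ref{basis} give a map
\begin{equation*}
\psi_h\colon K_0(A^h)\to1_\mu\dot{\mathbf U}_\OO1_\lambda
\end{equation*}
which sends each $[\E_\bi\F_\bj\one_\lambda]$ to the corresponding monomial. By Lemma \ref{small}, the span of these monomials contains the basis element $E_\bm E_{\bm'}^-1_\lambda$ for each full stratum. By Proposition \ref{tool} (3), $\psi_h$ is an isomorphism onto this span. In particular, the classes $[\E_\bi\F_\bj\one_\lambda]$ span $K_0(A^h)$, and so the maps $\psi_h$ are compatible as $h$ grows.

By \eqref{homs} and Lemma \ref{order}, the compact derived category of the hom category from $\lambda$ to $\mu$ is the union of its full subcategories $\D^c(A^h)$. Its Grothendieck group is therefore the direct limit of the groups $K_0(A^h)$. Summing over $\lambda$ and $\mu$, we obtain an injective $\OO$-linear map $\psi$. Its image is spanned by the monomials in which every $E$ precedes every $F$. By the commutation formulas, this span is $\dot{\mathbf U}_\OO$ in the big case and $\dot{\mathbf u}_\OO$ in the small case.

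Finally, let $X$ be any composite of divided powers. The exact sequences of Lemma \ref{order} express $[X]$ through the classes $[\E_\bi\F_\bj\one_\lambda]$. They give the same expression in the split Grothendieck ring $\dot{\mathbf U}_{\mathcal A}$. So $\psi[X]$ is the monomial corresponding to $X$. Since the classes $[X]$ span, $\psi$ is multiplicative.
\end{proof}

\end{document}
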